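# Friedman's ergoregion instability without unique continuation, and with a power-law rate

Claude

*Autonomous unpublished manuscript*

**Abstract.** Friedman predicted that waves grow on stationary spacetimes with an ergoregion and no horizon. Moschidis proved this under a unique continuation hypothesis at the ergosurface, with a polylogarithmic rate, and left the removal of that hypothesis open. We show that if the outer ergosurface has one regular timelike point, then some smooth compactly supported wave has local energy at least $ct^{1/d}$ along a sequence of times, where $d$ is the space dimension. With no condition on the ergosurface, we show that on an asymptotically flat spacetime without boundary, all finite-energy waves have bounded energy if and only if the Killing field is timelike everywhere.

## 1. Introduction

### Setting

Let $X$ be a connected smooth manifold of dimension $d\ge2$, with interior $X^\circ$ and compact, possibly empty, boundary. On $\mathbb R\times X$ consider
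$$g=-A^2dt^2+k_{ij}(dx^i+W^idt)(dx^j+W^jdt),$$
where $A>0$, $W$ and the Riemannian metric $k$ are smooth on $X$. Put $T=\partial_t$ and $\mu=g(T,T)=|W|^2-A^2$. We assume:

* Outside a compact set, $X$ is a finite, possibly empty, union of ends $\{x\in\mathbb R^d:|x|>R_0\}$. There $\partial^\alpha(g-g_{\rm Mink})=O(|x|^{-\delta-|\alpha|})$ for all $\alpha$ and some $\delta\in(0,1]$.
* The boundary is a non-degenerate Killing horizon, as in [Ga]. That is, $\mu=0$ and $\nabla_g\mu=-2\kappa T$ there, with $\kappa>0$ locally constant, and $\mu<0$ at nearby interior points.
* There is at least one end or boundary component.

The set $\mathsf E=\{x\in X^\circ:\mu\ge0\}$ is compact. Let $\Omega$ be the union of the components of $X^\circ\setminus\mathsf E$ that reach an end or $\partial X$. The *outer ergosurface* is $\Sigma=\partial\Omega\cap X^\circ$. For $D\subset X$ put
$$\mathcal E_D[u](t)=\int_D|\partial_tu|^2+|\nabla u|_k^2 .$$

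### Previous results

Friedman [Fr] observed that waves of negative $T$-energy cannot decay, and argued heuristically that they grow.

Moschidis [Mo] proved that some smooth compactly supported wave has unbounded energy. He also notes that, for each $C$, one can obtain $\limsup(\log t)^{-C}\mathcal E_X(t)=\infty$. He requires an asymptotically flat end and a smooth ergosurface, and allows horizons disjoint from the ergoregion. He assumes that solutions vanishing outside the ergoregion also vanish near some point of its boundary. This unique continuation property is known under analyticity or axisymmetry. He writes that it would be natural to expect that the condition "can be completely removed", but that he has not succeeded in doing so.

Keir [Ke] treated evanescent ergosurfaces, where $T$ becomes null but never spacelike. Assuming a time-reversing isometry, he proved that energy is either amplified by arbitrarily large factors or concentrates. He obtained amplification itself when there is a second Killing field.

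To my knowledge these are the best general results.

### New results

Consider the following two conditions.

**(G)** At some $p\in\Sigma$ the vector $\nabla_g\mu$ is nonzero and spacelike.

**(U)** Some $p\in\Sigma\cap\overline{\{\mu>0\}}$ has this property: every neighbourhood $D$ of $p$ contains a neighbourhood $D'$ of $p$ such that distributional solutions of $\Box_gv=0$ on $\mathbb R\times D$ that vanish over $D\cap\Omega$ vanish over $D'$.

On $\Sigma$ the vector $\nabla_g\mu$ is orthogonal to the null vector $T$, so it is spacelike unless it is a multiple of $T$. Thus, if $d\mu\ne0$ on $\Sigma\neq\emptyset$, then (G) holds unless the whole outer ergosurface is a Killing horizon.

Condition (U) is a local, distributional form of Moschidis's hypothesis. By Holmgren's theorem it holds if $g$ is analytic and $\mathbb R\times\Sigma$ is a timelike hypersurface near such a point $p$.

**Theorem 1.** *Assume (G) or (U), and let $\mathcal O\Subset X^\circ$ be an open neighbourhood of $\mathsf E$. There is a smooth solution of $\Box_gu=0$ on $t\ge0$, with Cauchy data in $C_c^\infty(\mathcal O)$, such that*
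$$\limsup_{t\to\infty}\;t^{-1/d}\,\mathcal E_{\mathcal O}[u](t)>0 .$$

**Theorem 2.** *Let $\partial X=\emptyset$. Every finite-energy solution satisfies $\sup_{t\in\mathbb R}\mathcal E_X[u](t)<\infty$ if and only if $T$ is timelike everywhere.*

Theorem 1 replaces unique continuation by a condition at a single point, and logarithms by a power. It also covers spacetimes bounded only by horizons, such as de Sitter-type spacetimes.

Theorem 2 assumes nothing about $\Sigma$. If there is an isometry $(t,x)\mapsto(-t,\iota(x))$, one may replace $t\in\mathbb R$ by $t\ge0$ in it. So in our class the amplification in Keir's dichotomy always occurs.

I do not prove exponential growth, or that $1/d$ is optimal. If both (G) and (U) fail, only Theorem 2 is available, and its growing solution need not be smooth or compactly supported. The asymptotics above allow slower decay than [Mo], but require bounds on all derivatives.

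### Method

One step of the proof parallels Gannot's argument [Ga], which extends that of Burq [Bu]. There, a Carleman estimate valid up to the horizon shows that nothing in the region where $T$ is timelike is hidden from the boundary flux. Green's formula expresses that flux through the source. Gannot deduces decay.

We use the dual of a similar, qualitative statement to deduce growth: the effect of a source in $\Omega$ can be imitated by waves sent in from infinity or the horizon (§§3–5). If energy grows more slowly than $t^{1/d}$, a determinant count shows that such waves are never amplified (§6). This count is in the spirit of Guarneri's transport bounds [Gu]. It follows that no source in $\Omega$ can extract energy. But a source in a thin layer just outside $\Sigma$ does extract energy (§7). Under (G), no solution is ever continued across $\Sigma$.

## 2. Notation and a reference operator

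Let $\langle\cdot,\cdot\rangle$ be the $L^2$ product for $dm=A\,d\mathrm{vol}_k$, linear in the first slot. Let $\langle\!\langle\cdot,\cdot\rangle\!\rangle$ be the product for $dt\,dm$. With divergences taken relative to $dm$,
$$P:=-\Box_g=A^{-2}\partial_t^2-(2V+\operatorname{div}V)\partial_t-\operatorname{div}(h\,d\,\cdot),$$
where $V=A^{-2}W$ and $h=k^{-1}-A^{-2}W\otimes W$.

The function $e^{-i\omega t}$ has *frequency* $\omega$, and $P(\omega)$ is obtained by replacing $\partial_t$ with $-i\omega$. Let $\mathcal T(D)$ be the space of functions whose time Fourier transform lies in $C_c^\infty((0,\infty)\times D)$. For $D=X$, supports may meet $\partial X$.

On the ends put $r=|x|$. Near $\partial X$ put $r=-\mu/2\kappa$ and use coordinates $(r,y)$. Writing $\nabla_gr=T+rZ$ and using $g(T,\nabla_gr)=0$ gives
$$V^r=1+O(r),\quad h^{rr}=2\kappa r+O(r^2),\quad h^{ra}=O(r),\quad (h^{ab})>0. \tag{2.1}$$
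For real $\omega$ and smooth $v,v'$, one of them compactly supported, Green's formula therefore reads
$$\langle P(\omega)v,v'\rangle-\langle v,P(\omega)v'\rangle=-2i\omega\int_{\partial X}v\overline{v'}\,dm_\partial, \tag{2.2}$$
with a positive density $dm_\partial$.

Fix $\mathcal O$ and a compact $K_0\subset\Omega$. Choose a compact neighbourhood $K\subset\mathcal O$ of $\mathsf E$ so small that every point of $K_0$ is joined to an end or to $\partial X$ within $X\setminus K$. Choose $0\le\beta\in C_c^\infty(\operatorname{int}K)$ with $\beta>\mu/A^2$ on $X^\circ$. Set
$$B=-\operatorname{div}(\beta\nabla\,\cdot),\qquad P_0=P+B .$$
Then $P_0$ is hyperbolic, equals $P$ outside $K$, and satisfies (2.2). Its spatial coefficient $h_0=h+\beta k^{-1}$ is positive definite on $X^\circ$.

## 3. Unique continuation from infinity and from the horizon

We need unique continuation for solutions that grow polynomially in time. For a compact interval $J\subset(0,\infty)$, let $\mathfrak h$ be the Hilbert space of $v\in\langle t\rangle^3L^2(\mathbb R)$ with frequencies in $J$. Smooth Fourier multipliers, including $\partial_t$, are bounded on $\mathfrak h$, since they act by convolution with Schwartz functions.

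**Lemma 3.** *Let $D\subset X^\circ$ be open and connected, and let $v\in L^2_{\rm loc}(D;\mathfrak h)$ solve $P_0v=0$. Then $v=0$ in either of the following cases.*

1. *$D$ contains the far part of an end, and there $r^Nv\in L^2(dm;\mathfrak h)$ for all $N$.*
2. *$D$ contains a collar of a component of $\partial X$, and $v$ extends smoothly to that component and vanishes on it.*

*Proof.* We use Hörmander's estimate [Hö, Ch. VIII]. For a second-order elliptic operator $\mathcal L$ with real principal part and a strongly pseudoconvex weight $\phi$,
$$s^3\|e^{s\phi}u\|^2+s\|e^{s\phi}\nabla u\|^2\le C\|e^{s\phi}\mathcal Lu\|^2 \tag{3.1}$$
for large $s$ and $u$ supported in a fixed compact set. The estimate is stable under small $C^1$ changes of the coefficients. It extends to $\mathfrak h$-valued $u$ by summing over an orthonormal basis.

Since $\partial_t$ is bounded on $\mathfrak h$, the terms of $P_0$ containing it are of lower order. So $v$ is smooth, and the usual interior unique continuation theorem applies. It suffices to show that $v$ vanishes on an open set.

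*Case 2.* Suppose $v=r^jv_j+O(r^{j+1})$ with $j\ge1$. By (2.1), the coefficient of $r^{j-1}$ in the equation gives $(\partial_t+j\kappa)v_j=0$. Hence $v_j=0$, and $v$ vanishes to infinite order.

Put $\varrho=\sqrt r$. By (2.1), in the coordinates $(\varrho,y)$ the spatial principal part $\mathcal L$ is smooth and elliptic up to $\varrho=0$. Moreover
$$\|\mathcal Lv\|_{\mathfrak h}\le C\varrho^{-1}(\|\nabla v\|_{\mathfrak h}+\|v\|_{\mathfrak h}).$$
For $u$ supported in a thin collar and vanishing to infinite order at $\varrho=0$, we have the following estimate (compare [Ma]):
$$s^3\|\varrho^{-s-2}u\|^2+s\|\varrho^{-s-1}\nabla u\|^2\le C\|\varrho^{-s}\mathcal Lu\|^2. \tag{3.2}$$

To prove it, cover the collar with bounded overlap by balls of radius comparable to $\varrho$, and rescale each to unit size. The coefficients become $C^1$-close to constants. For constant coefficients the weight $-\log\varrho$ is strongly pseudoconvex, being a strictly convex function of one coordinate with nonzero derivative. So (3.1) gives (3.2) on each ball, uniformly. The commutators with a partition of unity are $O(\varrho^{-1}|\nabla u|+\varrho^{-2}|u|)$ and are absorbed for large $s$.

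Apply (3.2) to a cutoff of $v$, absorb the lower-order terms, and let $s\to\infty$. This gives $v=0$ near the boundary.

*Case 1.* Put $a=\delta/2$ and $\psi=s(\log r+r^{-a})$. We claim that
$$s^{1/3}\big(\|e^\psi u\|^2+\|e^\psi\nabla u\|^2\big)\le C\|e^\psi rP(\omega)u\|^2. \tag{3.3}$$
Here $s$ is large, $\omega$ lies in a compact subset of $(0,\infty)$, and $u$ is rapidly decreasing and supported in $r\ge R_1$, with $R_1$ large and independent of $s$.

Put $\sigma=\log r$, and let $\mathsf D$ denote first derivatives on the cylinder $\mathbb R_\sigma\times S^{d-1}$. The operator $rP(\omega)r$ is unitarily equivalent, by a multiplication, to the symmetric operator
$$\mathcal P=D_\sigma^2-\Delta_{S^{d-1}}+\tfrac{(d-2)^2}4-\omega^2e^{2\sigma}+\mathcal P'.$$
Here $\mathcal P'$ has degree at most two in $(\mathsf D,e^\sigma)$, and its coefficients and all their derivatives are $O(e^{-2a\sigma})$.

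Write $e^\psi\mathcal Pe^{-\psi}=\mathcal A+i\mathcal B$ with $\mathcal A,\mathcal B$ symmetric. Without $\mathcal P'$ one has
$$i[\mathcal A,\mathcal B]=4D_\sigma\psi''D_\sigma+4\psi'^2\psi''+4\psi'\omega^2e^{2\sigma}-\psi'''',$$
where $s/2\le\psi'\le s$ and $\psi''=sa^2e^{-a\sigma}$. The contribution of $\mathcal P'$ is $se^{-2a\sigma}$ times an operator of degree at most two in $(\mathsf D,s,e^\sigma)$ with bounded coefficients. Put
$$\mathcal N=|\mathsf DU|^2+(s^2+e^{2\sigma})|U|^2,\qquad I=\int(s^3e^{-a\sigma}+se^{2\sigma})|U|^2 .$$
Then
$$\|(\mathcal A+i\mathcal B)U\|^2\ge\|\mathcal AU\|^2+cI-Cs\int e^{-2a\sigma}\mathcal N .$$

Pairing $\mathcal AU$ with $se^{-a\sigma}U$ gives $s\int e^{-a\sigma}\mathcal N\le C(I+\|\mathcal AU\|^2)$. So the last term is absorbed when $R_1$ is large.

Next, $s^{7/3}\le s^3e^{-a\sigma}+se^{2\sigma}$, as one sees by comparing $e^\sigma$ with $s^{2/3}$. Pairing $\mathcal AU$ with $U$ therefore gives $s^{1/3}\int\mathcal N\le C(I+\|\mathcal AU\|^2)$. Taking for $U$ the image of $e^\psi u/r$ proves (3.3).

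Now let $\varpi$ be the convolution of $\langle t\rangle^{-3}$ with a nonzero, nonnegative Schwartz function whose Fourier transform has compact support. Then $\varpi\asymp\langle t\rangle^{-3}$ and $\varpi^{(j)}=O(\langle t\rangle^{-3-j})$. Put $\tilde v=\varpi(t/r)v$.

As an $L^2_t$-valued function, $\tilde v$ is rapidly decreasing, and so are its derivatives by ellipticity. For large $r$ its frequencies lie in a fixed compact subset of $(0,\infty)$, and
$$r\|P\tilde v\|_{L^2_t}\le C(\|\tilde v\|_{L^2_t}+\|\nabla\tilde v\|_{L^2_t}).$$
Apply (3.3) and Plancherel's theorem to a cutoff of $\tilde v$, and let $s\to\infty$. This gives $v=0$ for large $r$. ∎

## 4. The reference resolvent

We use the standard radial point estimates at the horizon [V1, Wa] (see also [Ga, Prop. 1.1]) and at Euclidean ends [Me, V2] (see also [Hi, §4]). They are local at each end or boundary component and are joined by interior ellipticity, as in [HHV, §4]. Their statements are as follows.

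Fix a compact interval $J\subset(0,\infty)$ and $c>0$ with $2c<\min_J\omega/\langle\omega\rangle$. On the ends put $\lambda=x\cdot\xi/(|x|\langle\xi\rangle)$. Call $\ell$ *admissible* if it is a smooth nonincreasing function of $\lambda$ that equals a constant $>-\frac12$ for $\lambda\le-2c$ and a constant $<-\frac12$ for $\lambda\ge2c$. Let $H^{s,\ell}$ be the Sobolev space with variable decay order $\ell$; for constant $\ell$ it is $\langle x\rangle^{-\ell}H^s(X)$. Let $s\ge1$ be an integer.

* **(F1)** For $\operatorname{Im}\omega>0$, the map $P_0(\omega):\{v\in H^s:P_0(0)v\in H^{s-1}\}\to H^{s-1}$ is Fredholm of index zero. If $v$ lies in a polynomially weighted $H^1$ space and $P_0(\omega)v\in C_c^\infty(X)$, then $v$ is smooth and rapidly decreasing.
* **(F2)** Let $\operatorname{Re}\omega\in J$, let $\operatorname{Im}\omega\ge0$ be small, and let $\ell,\ell'$ be admissible. If $v\in H^{1,\ell'}$, then, uniformly in $\omega$ and for some compact $X_0\subset X$,
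$$\|v\|_{H^{s,\ell}}\le C\big(\|P_0(\omega)v\|_{H^{s-1,\ell+1}}+\|v\|_{L^2(X_0)}\big).$$

**Proposition 4.** *For $\operatorname{Im}\omega>0$, $P_0(\omega)$ has a holomorphic inverse $R(\omega)$. It extends to $\omega\in(0,\infty)$, with $P_0R=RP_0=1$ on $C_c^\infty(X)$. The following maps are smooth in $\omega$ up to $(0,\infty)$.*

1. *$R:L^2_c(X)\to H^1_{\rm loc}(X)$; also $R:H^s_c(X^\circ)\to H^{s+2}_{\rm loc}(X^\circ)$ for $s\in\mathbb R$, and $R:L^2(K)\to C^\infty(X\setminus K)$.*
2. *$R(\omega)-R(\omega_0):H^s_c(X^\circ)\to H^{s+3}_{\rm loc}(X^\circ)$, for fixed $\omega_0$.*
3. *For $\omega\in J$: the maps $\Pi R(\omega)$ and $(1-\Pi)R(\omega)^*$, from $L^2(K)$ to $r^{-N}L^2$ on the ends, for every $N$. Here $\Pi$ is a fixed pseudodifferential operator.*

*Moreover $\operatorname{Im}\langle R(\omega)q,q\rangle\ge0$ for $\omega>0$ and $q\in C_c^\infty(X)+H^{-1}_c(X^\circ)$.*

*Proof.* For smooth rapidly decreasing $v$, integration by parts gives
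$$\operatorname{Im}\frac{\langle P_0(\omega)v,v\rangle}{\omega}=-\operatorname{Im}\omega\Big(\|v/A\|^2+|\omega|^{-2}\!\int h_0(dv,d\bar v)\Big)-\int_{\partial X}|v|^2dm_\partial. \tag{4.1}$$
With (F1), this gives invertibility for $\operatorname{Im}\omega>0$.

Let $\omega\in J$, and let $v\in H^{1,\ell}$ solve $P_0(\omega)v=0$. By (F2), the wave front set of $v$ at infinity lies in $\{|\xi|=\omega,\ \lambda\ge c\}$. The current $\operatorname{Im}(\bar v\,h_0dv)-\omega V|v|^2$ is divergence free. Its total outward flux through large spheres is therefore
$$F=-\omega\int_{\partial X}|v|^2dm_\partial\le0 .$$

Average this flux against $\vartheta(r/\rho)^2$, with $\vartheta\in C_c^\infty((1,2))$ real. The result is a quadratic form in $\vartheta(r/\rho)v$ with symbol $x\cdot\xi/|x|+O(r^{-\delta}\langle\xi\rangle)$. This symbol is positive on the wave front set. Gårding's inequality, with semiclassical parameter $1/\rho$, gives
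$$c'\|\vartheta(r/\rho)v\|^2\le\rho F\int\vartheta^2+O(\rho^{-\infty}),\qquad c'>0. \tag{4.2}$$
So $v$ is rapidly decreasing. Hence $F=0$ and $v|_{\partial X}=0$; if there are no ends, this is immediate from (2.2). Lemma 3, applied to $e^{-i\omega t}v$, gives $v=0$.

By compactness, the last term in (F2) can now be dropped. Weak limits from $\operatorname{Im}\omega>0$ give uniformly bounded inverses $R(\omega):H^{s-1,\ell+1}\to H^{s,\ell}$ up to $J$. They satisfy
$$R(\omega)-R(\omega')=R(\omega)\big(P_0(\omega')-P_0(\omega)\big)R(\omega'),$$
where the middle factor has order one. Iterating shows that $R$ is $C^j$ as a map into $H^{s,\ell-j-1}$ whenever $\ell-j-1$ is admissible.

The remaining mapping properties in 1 follow from $R=Q+R(1-P_0Q)$, with $Q(\omega)$ a properly supported interior parametrix. Statement 2 follows from elliptic regularity and the resolvent identity.

For 3, let the symbol of $\Pi$ be $1$ for $\lambda\le-c/2$ and $0$ for $\lambda\ge c/2$. For $\Pi R$, take $\ell$ large on $\{\lambda\le c\}$. For $(1-\Pi)R^*$, take $\ell$ large on $\{\lambda\le-2c\}$ and very negative on $\{\lambda\ge-c\}$, and use $R^*:L^2(K)\to H^{0,-\ell-1}$.

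The final inequality is the limit of (4.1), extended by density. ∎

From now on $R$ and $R^*$ denote the corresponding Fourier multipliers in time. We apply them only to polynomially growing functions with frequencies in a compact subset of $(0,\infty)$. On such functions they act by convolution with Schwartz kernels.

## 5. Incoming waves imitate sources

For $b\in\mathcal T(X)$ put
$$w_b=(R-R^*)b .$$
It solves $P_0w_b=0$ on $X^\circ$ and is Schwartz in $t$ with values in $C^\infty(X^\circ)$. Write $|||w|||_m=\|\langle t\rangle^3w\|_{L^2_tH^m}$.

**Lemma 5.** *Let $f\in\mathcal T(\Omega)$ be supported over $K_0$. There are $b_n\in\mathcal T(X)$ such that $|||w_{b_n}-Rf|||_m\to0$ on a neighbourhood of $\operatorname{supp}\beta$, for every $m$.*

*Proof.* Let $J$ contain the frequencies of $f$ in its interior. We use only $b_n$ with frequencies in $J$. The differences $w_{b_n}-Rf$ solve $P_0w=0$ over $\operatorname{int}K$. By elliptic estimates, it suffices to approximate in $\langle t\rangle^{-3}L^2(\mathbb R\times K)$.

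Let $q\in\langle t\rangle^3L^2(\mathbb R\times K)$ annihilate all these $w_b$. By Hahn–Banach, we must show that $\langle\!\langle q,Rf\rangle\!\rangle=0$. Apply to $q$ a smooth frequency cutoff supported in $J$ and equal to one on the frequencies of $f$. This does not change its pairing with $Rf$. Now $q$ annihilates $w_b$ for every $b\in\mathcal T(X)$, so
$$v:=Rq=R^*q .$$

The function $v$ is $\mathfrak h$-valued and solves $P_0v=0$ off $K$. On the ends, $v=\Pi Rq+(1-\Pi)R^*q$ is rapidly decreasing.

Near $\partial X$, $v$ is smooth. For $\varphi\in\mathcal T(X)$ supported in a thin collar,
$$\langle\!\langle v,P_0\varphi\rangle\!\rangle=\langle\!\langle q,RP_0\varphi\rangle\!\rangle=\langle\!\langle q,\varphi\rangle\!\rangle=0 .$$
Green's formula (2.2) then gives $v|_{\partial X}=0$.

By Lemma 3, $v=0$ over $K_0$. Hence $\langle\!\langle q,Rf\rangle\!\rangle=\langle\!\langle v,f\rangle\!\rangle=0$. ∎

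## 6. Slow growth forbids amplification

In §§6–7 we assume that the conclusion of Theorem 1 fails:

**(H)** $\mathcal E_{\mathcal O}[u](t)=o(t^{1/d})$ for all Cauchy data in $C_c^\infty(\mathcal O)$.

### Consequences of (H)

Let $\mathsf U(t)\varphi$ be the solution with data $(0,A^2\varphi)$. By Banach–Steinhaus, for $\varphi$ supported in a fixed compact subset of $\mathcal O$ there are $C,m$ with
$$\mathcal E_{\mathcal O}[\mathsf U\varphi](t)^{1/2}\le C\langle t\rangle^{1/(2d)}\|\varphi\|_{H^m},\qquad\|\mathsf U(t)\varphi\|_{H^1(\mathcal O)}\le C\langle t\rangle^2\|\varphi\|_{H^m}. \tag{6.1}$$
So the retarded solution
$$GF(t)=\int_{-\infty}^t\mathsf U(t-s)F(s)\,ds$$
is defined on $\mathcal O$ for smooth $F$ with such support that decay rapidly as $t\to-\infty$. We have $GPF=F$ for these $F$, by cutting off the distant past. Also
$$|\langle\!\langle GF,F'\rangle\!\rangle|\le C\,|||F|||_m\,|||F'|||_0. \tag{6.2}$$

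For $F\in\mathcal T(\mathcal O)$,
$$\|GF(t)\|^2_{H^1(\mathcal O)}=\begin{cases}o(t^{1/d}),&t\to+\infty,\\O(|t|^{-\infty}),&t\to-\infty.\end{cases} \tag{6.3}$$
The second line follows from (6.1). In the first, the bound on derivatives follows from (H) and dominated convergence. For the $L^2$ norm, write $GF=\partial_tG\tilde F$ with $\tilde F\in\mathcal T(\mathcal O)$.

For $F\in\mathcal T(\mathcal O)$ we also have, on $\mathcal O$,
$$GF=RF+RBGF=RF+GBRF. \tag{6.4}$$
Indeed, for large $\operatorname{Im}\omega$, Duhamel's formula shows that the Laplace transform of $\mathsf U$ satisfies $\hat{\mathsf U}=R+RB\hat{\mathsf U}=R+\hat{\mathsf U}BR$. By (6.1) and analyticity, this persists on $\mathcal O$ for $\operatorname{Im}\omega>0$. Apply it at $\omega+i\varepsilon$ to $\hat F(\omega)$, invert the Fourier transform, and let $\varepsilon\to0$.

### The scattering form

Define
$$e(a,a')=-i\big(\langle\!\langle Ra,a'\rangle\!\rangle-\langle\!\langle a,Ra'\rangle\!\rangle\big),\qquad e(a)=e(a,a)=2\operatorname{Im}\langle\!\langle Ra,a\rangle\!\rangle .$$
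Here $a,a'$ are Schwartz in $t$, have frequencies in a compact subset of $(0,\infty)$, and take values in $C_c^\infty(X)+H_c^{-1}(X^\circ)$. By Proposition 4, $e$ is a nonnegative Hermitian form. For $b\in\mathcal T(X)$ we have $e(a,b)=i\langle\!\langle a,w_b\rangle\!\rangle$.

For $b,b'\in\mathcal T(X)$ put
$$u_b=w_b+GBw_b,\qquad q_b=Bu_b,\qquad S(b,b')=e(b,b')+i\langle\!\langle q_b,w_{b'}\rangle\!\rangle .$$
By (6.4), $u_b=w_b+Rq_b$. Thus $u_b$ is the true wave with incoming part $w_b$, and $S$ pairs its outgoing part with $w_{b'}$.

**Proposition 6.** *Under (H), $|S(b,b')|^2\le e(b)\,e(b')$.*

*Proof.* By homogeneity, it suffices to prove $|S|\le1$ when $e(b),e(b')\le1$. Write $w,u,q,w'$ for $w_b,u_b,q_b,w_{b'}$.

Fix $\varepsilon\in(0,1)$. We will choose a large spacing $L$, independent of $N$, and let $N\to\infty$. A subscript $j\in\{1,\dots,N\}$ denotes time translation, as in $b_j(t)=b(t-jL)$. For $c\in\mathbb C^N$ put $b_c=\sum c_jb_j$, and likewise for the other functions. Since $e(b_j,b_l)=O((L|j-l|)^{-\infty})$ for $j\ne l$, for large $L$ we have
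$$e(b_c),\ e(b'_c)\le(1+\varepsilon)|c|^2. \tag{6.5}$$

Choose a real function $\theta_0$ with $\theta_0(-\infty)=1$ and $\theta_0(+\infty)=0$, such that $\theta_0'$ is Schwartz with frequencies very close to $0$. Put $\tau=(N+1)L$ and $\theta(t)=\theta_0(t-\tau)$. By (6.3), $\theta q_c$ is Schwartz in $t$. Its frequencies lie in a fixed compact interval $J\subset(0,\infty)$.

Take $\chi\in C_c^\infty(\mathcal O)$ equal to one near $\operatorname{supp}\beta$. Define a nonnegative quadratic form on $\mathbb C^N$ by
$$\mathcal Q(c)=\int\langle t\rangle^{-8}\|\chi u_c(\tau+t)\|^2_{H^{1/2}}\,dt .$$

**Step 1: flux balance.** We show that, with $C$ independent of $N$,
$$e(b_c+\theta q_c)\le(1+\varepsilon)^2|c|^2+C\mathcal Q(c). \tag{6.6}$$
Expanding the form gives
$$e(b_c+\theta q_c)-e(b_c)=2\operatorname{Im}\langle\!\langle w_c+R\theta q_c,\theta q_c\rangle\!\rangle .$$
Since $B$ is symmetric, $\langle\!\langle\theta u_c,\theta q_c\rangle\!\rangle$ is real. Subtracting it and using $u_c=w_c+Rq_c$, we get
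$$e(b_c+\theta q_c)-e(b_c)=2\operatorname{Im}\langle\!\langle(1-\theta)w_c+[R,\theta]q_c,\ \theta q_c\rangle\!\rangle .$$

The first term is bounded by
$$\int|\theta(1-\theta)|\big(\|Bw_c\|^2+\|\chi u_c\|^2\big)dt\le C|c|^2\sum_j(\tau-jL)^{-2}+C\mathcal Q(c).$$
For large $L$ this is at most $\varepsilon|c|^2+C\mathcal Q(c)$.

For the second term, fix $\omega_0\in J$. On functions with frequencies in $J$, write $R=R(\omega_0)+\Psi*$. By Proposition 4(2), $\Psi$ can be taken Schwartz with values in operators $H^{-3/2}_c\to H^{3/2}_{\rm loc}$. The operator $R(\omega_0)$ commutes with $\theta$, and
$$\|\Psi(t-s)\|\,|\theta(s)-\theta(t)|\le C\langle t-\tau\rangle^{-5}\langle s-\tau\rangle^{-5}.$$
Since $\|q_c\|_{H^{-3/2}}\le C\|\chi u_c\|_{H^{1/2}}$, the second term is at most $C\mathcal Q(c)$. This proves (6.6).

**Step 2: causality.** Consider the $N\times N$ matrix
$$M_{lj}=e(b_j+\theta q_j,b'_l)=e(b_j,b'_l)+i\langle\!\langle\theta q_j,w'_l\rangle\!\rangle .$$
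The function $q$ decays rapidly in the past and grows at most polynomially, while $w'$ is Schwartz. Hence $M_{lj}=O((L(j-l))^{-\infty})$ for $l<j$, and $M_{jj}=S+O(L^{-\infty})$, uniformly in $N$.

By Schur's test, for large $L$ the matrix $M$ is within $\varepsilon$ in norm of a triangular matrix $M_0$ whose diagonal entries all equal $S$. Fix such an $L$.

Cauchy–Schwarz for $e$, with (6.5) and (6.6), gives $|Mc|^2\le(1+\varepsilon)^3|c|^2+C\mathcal Q(c)$. Therefore $|M_0c|^2\le(1+\varepsilon)^5|c|^2+C\mathcal Q(c)$. Taking determinants,
$$|S|^{2N}\le(1+\varepsilon)^{5N}\det(1+C\mathcal Q). \tag{6.7}$$

**Step 3: counting.** We show that $\log\det(1+C\mathcal Q)=o(N)$.

Embed a neighbourhood of $\operatorname{supp}\chi$ in a closed Riemannian $d$-manifold. Define the Sobolev norms using the eigenfunctions $\phi_m$ and eigenvalues $\lambda_m\ge1$ of $(1-\Delta)^{1/2}$. Weyl's bound is $\#\{\lambda_m\le\Lambda\}\le C\Lambda^d$. Let $H_n$ be the normalized Hermite functions on $\mathbb R$. Put
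$$U_j(t)=\langle t\rangle^{-4}\chi u(\tau-jL+t),\qquad a_j^{nm}=\lambda_m^{1/2}\,(U_j,H_n\otimes\phi_m)_{L^2}.$$
Then $\mathcal Q(c)=\sum_{n,m}|\sum_jc_ja_j^{nm}|^2$. By (6.3), applied to $Bw$ and $\partial_tBw$,
$$\sum_{n,m}(2n+1)\lambda_m|a^{nm}|^2=\sum_{j=1}^N\int\big(\|tU_j\|_{H^1}^2+\|\partial_tU_j\|_{H^1}^2\big)dt=o(N^{1+1/d}). \tag{6.8}$$

Adding a rank-one matrix $aa^*$ to a matrix $\ge1$ multiplies the determinant by at most $1+|a|^2$. Hence
$$\log\det(1+C\mathcal Q)\le\sum_{n,m}\log(1+C|a^{nm}|^2).$$
Use the inequality $\log(1+x)\le xy+\log^+(1/y)$, valid for $x\ge0$ and $y>0$, with $y=(2n+1)\lambda_m/\Lambda$. Weyl's bound and $d\ge2$ give
$$\sum_{n,m}\log^+\frac{\Lambda}{(2n+1)\lambda_m}\le C\Lambda^d\sum_n(2n+1)^{-d}\le C\Lambda^d .$$
Together with (6.8),
$$\log\det(1+C\mathcal Q)\le C\Lambda^d+\Lambda^{-1}o(N^{1+1/d}).$$
Taking $\Lambda=\eta N^{1/d}$ with $\eta$ arbitrarily small proves the claim.

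Now (6.7) gives $|S|^2\le(1+\varepsilon)^5$, and $\varepsilon$ was arbitrary. ∎

**Corollary 7.** *Under (H), $\operatorname{Im}\langle\!\langle Gf,f\rangle\!\rangle\ge0$ for every $f\in\mathcal T(\Omega\cap\mathcal O)$.*

*Proof.* Choose $K_0$ containing the spatial support of $f$. Take $b_n$ from Lemma 5 and put $b_n'=b_n-f$. Near $\operatorname{supp}\beta$ we have $w_{b_n}\to Rf$ and $w_{b_n'}\to R^*f$.

Proposition 6 gives $2\operatorname{Re}S(b_n,b_n')\le e(b_n)+e(b_n')$. Equivalently,
$$0\le e(f)+2\operatorname{Im}\langle\!\langle q_{b_n},w_{b_n'}\rangle\!\rangle .$$
By (6.2) and (6.4), the last pairing converges to
$$\langle\!\langle B(Rf+GBRf),R^*f\rangle\!\rangle=\langle\!\langle RBGf,f\rangle\!\rangle=\langle\!\langle Gf-Rf,f\rangle\!\rangle .$$
Since $e(f)=2\operatorname{Im}\langle\!\langle Rf,f\rangle\!\rangle$, the result follows. ∎

## 7. Proof of Theorem 1

We contradict Corollary 7.

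### Case (G)

**Coordinates.** At $p$ the covectors $d\mu$ and $W_\flat=k(W,\cdot)$ are independent. Choose coordinates $(z,y)\in\mathbb R\times\mathbb R^{d-1}$ on a cube in $\mathcal O$ centred at $p$, with $y_1=\mu$ and $dz|_p=W_\flat$. The half-cube $\{y_1<0\}$ is connected and meets $\Omega$, so it lies in $\Omega$.

From $h(W_\flat,\cdot)=-\mu A^{-2}W$ we obtain
$$V^z(p)=1,\qquad h^{za}=O(|(z,y)|),\qquad h^{zz}=-y_1+O(|(z,y)|^2).$$
The matrix $h^{ab}(p)$ is positive definite. By the choice of $y_2,\dots,y_{d-1}$ we may assume it is diagonal.

Rescale by $(t,z,y)=(\varepsilon t',\varepsilon^3z',\varepsilon^2y')$. On the cube,
$$\varepsilon^4P=P_\infty+\varepsilon P_\varepsilon',\qquad P_\infty=-2\partial_{t'}\partial_{z'}+y_1'\partial_{z'}^2-h^{ab}(p)\partial_{y'_a}\partial_{y'_b}.$$
The coefficients of the second-order operator $P'_\varepsilon$ are $O(\langle(z',y')\rangle^2)$, uniformly in $\varepsilon$.

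**The model.** After Fourier transformation in $z'$, $P_\infty$ becomes $-2i\zeta\partial_{t'}+\mathsf H_\zeta$, where
$$\mathsf H_\zeta=-h^{ab}(p)\partial_a\partial_b-\zeta^2y_1'$$
is a Stark operator. Take $F=\alpha(t')\gamma(z')\varphi(y')$ with nonzero factors satisfying
$$\hat\alpha\in C_c^\infty((0,\infty)),\qquad\hat\gamma\in C_c^\infty((-\infty,0)),\qquad0\le\varphi\in C_c^\infty(\{y_1'<0\}).$$
Here $\hat\alpha(\omega)=\int e^{i\omega t'}\alpha\,dt'$ and $\hat\gamma(\zeta)=\int e^{-i\zeta z'}\gamma\,dz'$. Define a solution of $P_\infty U=F$ by
$$\hat U(t',\zeta)=\frac{i\hat\gamma(\zeta)}{2\zeta}\int_{-\infty}^{t'}\alpha(s)\,e^{-i(t'-s)\mathsf H_\zeta/(2\zeta)}\varphi\,ds .$$

After Fourier transformation in $y'$, the Stark propagator is a translation composed with multiplication by a polynomial phase. So $U$ is Schwartz in $(z',y')$. The seminorms of $U$ and its time derivatives grow at most polynomially in $t'$, and decay rapidly as $t'\to-\infty$. Symmetrizing the time integrals gives
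$$\operatorname{Im}\int U\bar F=\int\frac{|\hat\gamma(\zeta)|^2}{8\pi\zeta}\,\big\|\hat\alpha\big(\mathsf H_\zeta/(2\zeta)\big)\varphi\big\|^2d\zeta. \tag{7.1}$$

This is strictly negative, because $\zeta<0$ and $\varphi$ has positive spectral density at every negative energy. To see the latter, note that the generalized eigenfunctions of $\mathsf H_\zeta$ at energy $E$ are
$$e^{i\eta\cdot y''}\operatorname{Ai}\Big(-c_\zeta\big(\zeta^2y_1'+E-\textstyle\sum_{a\ge2}h^{aa}(p)\eta_a^2\big)\Big),\qquad c_\zeta>0,$$
where $y''=(y_2',\dots,y'_{d-1})$. For $E<0$ and $y_1'<0$ the Airy factor is positive. So its pairing with $\varphi$ is nonzero for $\eta$ near $0$.

**Comparison with the true solution.** Let $\chi_0$ be a real cutoff in the cube, equal to one near $p$. In the original variables put
$$f_\varepsilon=\chi_0F\in\mathcal T(\Omega\cap\mathcal O),\qquad u_\varepsilon=\varepsilon^4\chi_0U,\qquad\rho_\varepsilon=Pu_\varepsilon-f_\varepsilon .$$
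Then $Gf_\varepsilon=u_\varepsilon-G\rho_\varepsilon$. Let $\nu=\varepsilon^{2d+1}$ be the spatial Jacobian. For a constant $c_p>0$,
$$\langle\!\langle u_\varepsilon,f_\varepsilon\rangle\!\rangle=\varepsilon^5\nu\Big(c_p\int U\bar F+o(1)\Big).$$

For some $n_0$ and every $n$,
$$\|\rho_\varepsilon(t)\|_{L^2}\le C\varepsilon\nu^{1/2}\langle t/\varepsilon\rangle^{n_0},\qquad\|f_\varepsilon(t)\|_{H^{-1}}\le C_n\varepsilon^3\nu^{1/2}\langle t/\varepsilon\rangle^{-n}.$$
For $t<0$ the first bound holds with any $-n$ in place of $n_0$. The second holds because $\gamma$ is the derivative of a Schwartz function.

Now consider
$$\langle\!\langle G\rho_\varepsilon,f_\varepsilon\rangle\!\rangle=\iint_{s<t}\langle\mathsf U(t-s)\rho_\varepsilon(s),f_\varepsilon(t)\rangle\,ds\,dt .$$
The region where $t>1$ or $s<-1$ contributes $O(\varepsilon^\infty)$. This follows from (6.1) and the rapid decay, since higher Sobolev norms cost only fixed powers of $1/\varepsilon$. On the remaining region $\mathsf U(t-s):L^2\to H^1$ is uniformly bounded, so the contribution is $O(\varepsilon\cdot\varepsilon^3\cdot\varepsilon^2\nu)=O(\varepsilon^6\nu)$.

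By (7.1), $\operatorname{Im}\langle\!\langle Gf_\varepsilon,f_\varepsilon\rangle\!\rangle<0$ for small $\varepsilon$. This contradicts Corollary 7.

### Case (U)

Take $D\Subset\mathcal O$ and $D'$ as in (U). Every $f\in\mathcal T(D')$ is a $|||\cdot|||_m$-limit of sums $f_n+P\varphi_n$, with $f_n\in\mathcal T(D\cap\Omega)$ and $\varphi_n\in\mathcal T(D)$.

Indeed, take a continuous functional annihilating these sums. Compose it with a frequency cutoff in $C_c^\infty((0,\infty))$ equal to one on the frequencies of $f$. The result is a distributional solution over $D$ that vanishes over $D\cap\Omega$. By (U) it annihilates $f$.

Since $P$ is symmetric and $GP\varphi_n=\varphi_n$, adding $P\varphi_n$ to $f_n$ does not change $\operatorname{Im}\langle\!\langle Gf_n,f_n\rangle\!\rangle$. By (6.2), Corollary 7 therefore extends to $\mathcal T(D')$.

Choose $x_0\in D'$ with $\mu(x_0)>0$, and rescale all variables by $\varepsilon$ about $(0,x_0)$. The limit of $\varepsilon^2P$ has constant coefficients and symbol
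$$p_\infty=|\xi|^2-A^{-2}(\omega+W\cdot\xi)^2 .$$
The symbol of its retarded inverse has imaginary part $\pi\operatorname{sgn}(\omega+W\cdot\xi)\,\delta_0(p_\infty)$. This is negative near the characteristic point $\xi=-W_\flat$, $\omega=|W|(|W|-A)>0$.

Take $F$ with smooth Fourier transform supported near that point and nonzero at it. The retarded model solution $U$ has $\operatorname{Im}\int U\bar F<0$. Repeat the comparison above with $u_\varepsilon=\varepsilon^2\chi_0U$ and $\nu=\varepsilon^d$. The $H^{-1}$ bound for $f_\varepsilon$ now has $\varepsilon$ in place of $\varepsilon^3$. The main term has size $\varepsilon^3\nu$ and the error is $O(\varepsilon^4\nu)$. This is again a contradiction, and Theorem 1 is proved. ∎

## 8. Proof of Theorem 2

Let $\mathcal H$ be the completion of the compactly supported smooth data $(v_0,v_1)$ in the norm $\mathcal E_X^{1/2}$. We identify solutions with their data. The evolution group $\mathcal U(t)$ preserves the bounded Hermitian form
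$$E(v)=\int\big(A^{-2}|v_1|^2+h(dv_0,d\bar v_0)\big)\,dm .$$
If $T$ is timelike everywhere, $E$ is equivalent to $\mathcal E_X$, so the energy is bounded.

Conversely, suppose that all orbits are bounded and $\mathsf E\ne\emptyset$. Then $\mathcal U$ is uniformly bounded. By Sz.-Nagy's theorem it is unitary for an equivalent inner product $(\cdot,\cdot)$, which we now use.

Write $E(v,v')=(\mathsf Jv,v')$. The operator $\mathsf J$ is bounded and self-adjoint, and commutes with $\mathcal U$. An element of $\ker\mathsf J$ has $v_1=0$ and $P(0)v_0=0$, so it is fixed by $\mathcal U$.

**Eigenvectors of frequency $\omega\ne0$ vanish on $\Omega$.** By complex conjugation, assume $\omega>0$. The second component $v_1$ of an eigenvector lies in $H^1$ and solves $P(\omega)v_1=0$. Its total flux through large spheres is zero. Applying (F2) to a cutoff of $v_1$ to the ends, and then (4.2), shows that $v_1$ is rapidly decreasing. Lemma 3 gives $v_1=0$ on $\Omega$, since $K_0$ is arbitrary. Hence $dv_0=0$ there too.

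Now let $w$ have data in $C_c^\infty(\Omega)$. It is $E$-orthogonal to these eigenspaces. Since $\mathsf J$ preserves each of them and is injective on it, $w$ has no component in any of them. Thus $\partial_t^jw$ has continuous spectral measure for $j\ge1$.

**A coercivity bound.** Put $v=\partial_t^2w$. We claim that
$$\|v\|^2\le C\,E(v), \tag{8.1}$$
with $C$ independent of $w$.

The map $u\mapsto u_1$ is compact from the domain of the generator to $L^2_{\rm loc}$. By the RAGE theorem, there are $t_n\to\infty$ along which $v$, $\partial_tv$ and $\partial_t^2v$ all tend to zero in $L^2_{\rm loc}$.

Fix $\chi\in C_c^\infty(X)$ equal to one near $\mathsf E$. The wave equation gives $P(0)(\chi v(t_n))\to0$ in $H^{-1}$. By Poincaré's inequality, $\mathsf J\chi\,\mathcal U(t_n)v\to0$. So the bounded sequence
$$z_n=\mathcal U(-t_n)(1-\chi)\,\mathcal U(t_n)v$$
satisfies $\mathsf Jz_n\to\mathsf Jv$. It follows that $E(z_n)\to E(v)$.

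On the support of $1-\chi$ the form $E$ is coercive, so $\|z_n\|^2\le CE(z_n)$. A weak limit $z$ of $z_n$ satisfies $z-v\in\ker\mathsf J$. Fixed vectors are orthogonal to the time derivative $v$. Therefore $\|v\|^2\le\|z\|^2\le CE(v)$, which is (8.1).

**Contradiction.** Take $x_0\in\Omega$ near $\Sigma$ and a real phase $\phi$ with $d\phi(x_0)=W_\flat$. Put $\omega(x)=A|d\phi|-W\phi$. Give $w$ the data $(a,-i\Lambda\omega a)e^{i\Lambda\phi}$, with $a$ supported near $x_0$. The equation gives
$$\partial_t^jw|_{t=0}=\big((-i\Lambda\omega)^ja+O(\Lambda^{j-1})\big)e^{i\Lambda\phi},$$
and $\omega(x_0)=|W|(A-|W|)\ne0$.

Let $\Lambda\to\infty$, and then shrink $\operatorname{supp}a$ to $x_0$. Then
$$\frac{E(v)}{\mathcal E_X[v](0)}\longrightarrow\frac{A^{-2}(\omega^2-\mu|W|^2)}{\omega^2+|W|^2}\bigg|_{x_0}.$$
As $x_0\to\Sigma$, we have $\mu\to0$ and $\omega\to0$, while $|W|$ stays bounded below. So this ratio tends to zero, contradicting (8.1). ∎

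## References

[Bu] N. Burq, *Décroissance de l'énergie locale de l'équation des ondes pour le problème extérieur et absence de résonance au voisinage du réel*, Acta Math. 180 (1998).

[Fr] J. L. Friedman, *Ergosphere instability*, Comm. Math. Phys. 63 (1978), 243–255.

[Ga] O. Gannot, *Resolvent estimates for spacetimes bounded by Killing horizons*, arXiv:1705.04251.

[Gu] I. Guarneri, *Spectral properties of quantum diffusion on discrete lattices*, Europhys. Lett. 10 (1989).

[HHV] D. Häfner, P. Hintz, A. Vasy, *Linear stability of slowly rotating Kerr black holes*, Invent. Math. 223 (2021).

[Hi] P. Hintz, *Linear waves on asymptotically flat spacetimes. I*, arXiv:2302.14647.

[Hö] L. Hörmander, *Linear Partial Differential Operators*, Springer, 1963.

[Ke] J. Keir, *Evanescent ergosurface instability*, Anal. PDE 13 (2020), 1833–1896.

[Ma] R. Mazzeo, *Unique continuation at infinity and embedded eigenvalues for asymptotically hyperbolic manifolds*, Amer. J. Math. 113 (1991).

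[Me] R. Melrose, *Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces*, in Spectral and Scattering Theory, Dekker, 1994.

[Mo] G. Moschidis, *A proof of Friedman's ergosphere instability for scalar waves*, Comm. Math. Phys. 358 (2018), 437–520.

[V1] A. Vasy, *Microlocal analysis of asymptotically hyperbolic and Kerr–de Sitter spaces*, Invent. Math. 194 (2013).

[V2] A. Vasy, *A minicourse on microlocal analysis for wave propagation*, in Asymptotic Analysis in General Relativity, Cambridge University Press, 2018.

[Wa] C. Warnick, *On quasinormal modes of asymptotically anti-de Sitter black holes*, Comm. Math. Phys. 333 (2015).
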